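\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem*{Corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{keylemma}{Key Lemma}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{example}[lemma]{Example}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\p{\mathbb{P}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\cZ{\mathcal{Z}}
\def\fU{\mathfrak{U}}
\def\fV{\mathfrak{V}}
\def\e{\varepsilon}
\def\la{\lambda}
\def\hX{\hat{X}}
\def\an{\mathrm{an}}
\def\htop{h_{\mathrm{top}}}
\def\hint{h^{\mathrm{int}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\den}{den}
\newcommand{\pause}{\smallskip\begin{center}$\diamondsuit$\end{center}\smallskip}

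\begin{document}

\title[A non-Archimedean Gromov--Yomdin formula]{A Gromov--Yomdin formula over a complete non-Archimedean field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Favre, Truong and Xie bounded the topological entropy of a rational map over a complete non-Archimedean field by the logarithm of its largest dynamical degree. This bound is often strict, even for morphisms. We identify the missing term, an internal entropy carried by the completed residue fields. The bound still holds when this term is added to the metric entropy, and it then becomes an equality for every surjective endomorphism. For rational maps, equality can fail by a definite amount on all birational models, also over $\C$. We then disprove the conjecture that polarized endomorphisms of zero entropy have good reduction. Finally, we show that the conjectured invariance of entropy under base change is true for morphisms and false for rational maps.
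\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $f\colon X\dashrightarrow X$ be a dominant rational self-map of a projective variety\footnote{Our varieties are geometrically integral.} of dimension $d\ge1$. Its dynamical degrees are the limits $\la_i(f)=\lim_n (f^{n*}L^i\cdot L^{d-i})^{1/n}$, where $L$ is ample, see~\cite{DS,Tru,Dan}. We write $\la(f)=\max_i\la_i(f)$. Over $\C$, Gromov~\cite{Gro} and Dinh--Sibony~\cite{DS} showed that
\begin{equation}\label{eq:FTX}
\htop(f)\le\log\la(f).
\end{equation}
When $f$ is a regular map of a complex projective manifold, equality holds by Yomdin's theorem~\cite{Yom}, and it is realized by an invariant measure~\cite{New}.

Now let $k$ be a complete non-Archimedean field, and let $f$ act on the Berkovich space $X^{\an}$. The main theorem of Favre, Truong and Xie~\cite[Theorem~1]{FTX} says that~\eqref{eq:FTX} remains true. Yomdin's theorem does not: by~\cite[Theorem~2]{FTX} a morphism with good reduction has zero entropy, whatever its degrees. On $\p^1$ the gap in~\eqref{eq:FTX} has been studied by Favre and Rivera-Letelier~\cite{FR10,FR25}, who determined it for tame maps; see~\cite{BCK} for wild examples. Our purpose is to account for this gap in every dimension and characteristic.

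Let $\Gamma_n\subset X^n$ be the Zariski closure of the set of orbits of length $n$. The \emph{orbit space} $\hX=\varprojlim\Gamma_n^{\an}$ is compact and carries a continuous shift $\sigma$. When $f$ is regular, $(\hX,\sigma)$ is just $(X^{\an},f)$. Unlike a complex point, a point $x\in\hX$ has a large completed residue field $\cH(x)$, in which some of the complexity of $f$ may be stored. To measure it, take homogeneous coordinates of norm one for the first $n$ points of the orbit, and form all products of one coordinate from each point. Count how many of these elements of $\cH(x)$ are linearly independent over $k$ at a precision $\delta^n$. The exponential growth rate of this number, averaged against an invariant measure $\mu$, is the \emph{internal entropy} $\hint_\mu$ (Definition~\ref{def:int}). It vanishes when $\mu$ is carried by rigid points.

\begin{Theorem}\label{thm:main}
Let $f\colon X\dashrightarrow X$ be a dominant rational self-map of a projective variety over a complete non-Archimedean field.
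\begin{enumerate}
\item[(i)] Every $\sigma$-invariant Radon probability measure $\mu$ on $\hX$ satisfies
\[
h_\mu(\sigma)+\int\log[\cH(x):\cH(\sigma x)]\,d\mu(x)\ \le\ h_\mu(\sigma)+\hint_\mu\ \le\ \log\la(f).
\]
\item[(ii)] If $f$ is regular, then
\[
\max_\mu\left\{h_\mu(f)+\hint_\mu\right\}=\log\la(f),
\]
where $\mu$ ranges over the $f$-invariant Radon probability measures on $X^{\an}$.
\end{enumerate}
\end{Theorem}

Dropping the non-negative correction in (i) and applying the variational principle gives back~\eqref{eq:FTX}. Part (ii) shows for instance that~\eqref{eq:FTX} is an equality for any morphism whose invariant measures are all carried by rigid points. We also get an exact formula for balanced measures.

\begin{Corollary}
Suppose $k$ is algebraically closed, and let $f$ be an endomorphism of $\p^d_k$ of degree $q\ge2$. Let $\mu$ be a Radon probability measure such that $f^*\mu=q^d\mu$ and $f$ is \'etale $\mu$-almost everywhere. Then
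\[
h_\mu(f)=d\log q-\int\log[\cH(x):\cH(f(x))]\,d\mu(x).
\]
\end{Corollary}

The main example is the equilibrium measure of a separable endomorphism, see~\cite{CL,CLT}. The inequality $\ge$ is Rokhlin's classical argument, used on $\p^1$ in~\cite{FR10}. The new content is the opposite inequality.

The proof of Theorem~\ref{thm:main} uses linear algebra instead of models. For (i), we attach to separated orbits sections of a line bundle on $\Gamma_n$ that peak along them, and we show that these sections are independent. This is inspired by the count of zero-patterns in~\cite{RBG}. For (ii), we find about $\la(f)^n$ orbits on which one can interpolate with only an exponential loss. This replaces Yomdin's reparametrization lemma, and the measure is then built by Misiurewicz's method~\cite{Mis}. The definition of $\hint_\mu$ is in the spirit of Voiculescu's approximation entropy~\cite{Voi}.

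\pause

One would like to extend Theorem~\ref{thm:main}(ii) to rational maps. Over $\C$, Guedj~\cite{Gue} observed that~\eqref{eq:FTX} can be strict, but that the entropy depends on the birational model. It has been expected that the supremum of the entropy over all models equals $\log\la(f)$, see the introduction of~\cite{FTX}, and~\cite{DT} for related work. This fails over $\C$, and so does its non-Archimedean analogue.

\begin{Theorem}\label{thm:bir}
Let $k$ be $\C$ or a complete non-Archimedean field, and let $t\in k$ satisfy $0<|t|<1$. The surface map
\[
f(x,w)=\left(tx,\ \frac{w^2}{1+s(x)w^4}\right),\qquad s(x)=\frac{x}{1+x^2},
\]
has $\la(f)=4$, but its topological entropy is at most $\log2$ on every projective birational model. If $k$ is non-Archimedean, then $h_\mu(\sigma)+\hint_\mu\le\log2$ for every invariant measure on the orbit space of every such model.
\end{Theorem}

Here $\la_1(f)=\la_2(f)$, so the example says nothing about maps with a single dominant dynamical degree.

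\pause

We next ask when all the complexity is internal, that is, when $\htop(f)=0$. Following~\cite{FTX}, a morphism has \emph{good reduction} if it extends to an endomorphism of some flat projective model over the valuation ring $k^\circ$. Conjecture~1 of~\cite{FTX} predicts that a polarized endomorphism of zero entropy has good reduction. This holds on $\p^1$ by~\cite{FR10}. It fails on $\p^2$, over every non-trivially valued field.

\begin{Theorem}\label{thm:zero}
Let $k$ be a complete non-Archimedean field with residue field $\tilde k$, and let $t\in k$ satisfy $0<|t|<1$. Put $(q,A(x))=(2,x^2)$ if $\tilde k$ has characteristic $0$, and $(q,A(x))=(p,x^p-x)$ if $\tilde k$ has characteristic $p>0$. Then
\[
f(x,y)=\left(\frac{A(x)-y}{t},\ y^q+x+1\right)
\]
extends to an endomorphism of $\p^2_k$ of degree $q$ with $\htop(f)=0$. No iterate of $f$ has good reduction over any complete extension of $k$.
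\end{Theorem}

The bounded orbits of this map reduce to the paths of an algebraic correspondence over $\tilde k$. This correspondence has exponentially many cycles, but no two of them meet.

Finally, Conjecture~2 of~\cite{FTX} predicts that the entropy of a rational map does not change under a complete field extension $K/k$. It is proved there for curves, and for morphisms when $K$ is the completed algebraic closure of $k$.

\begin{Theorem}\label{thm:base}
Let $k$ be a complete non-Archimedean field.
\begin{enumerate}
\item[(i)] For every dominant rational self-map and every complete extension $K/k$, we have $\htop(\sigma_K)=\htop(\sigma)$. In particular $\htop(f_K)=\htop(f)$ if $f$ is regular.
\item[(ii)] If $k$ is not separably closed, there are a rational self-map $f$ of $\p^1_k\times\p^1_k$ and a finite extension $K/k$ such that $\htop(f)=0<\htop(f_K)$.
\end{enumerate}
\end{Theorem}

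\pause

Section~\ref{sec:int} introduces the internal entropy. Theorem~\ref{thm:main}(i) and the Corollary are proved in Section~\ref{sec:upper}, and Theorem~\ref{thm:main}(ii) in Section~\ref{sec:lower}. Sections~\ref{sec:bir} and~\ref{sec:zero} are devoted to Theorems~\ref{thm:bir} and~\ref{thm:zero}, and Appendix~\ref{sec:base} to Theorem~\ref{thm:base}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Internal entropy}\label{sec:int}

In this section we fix notation, define the internal entropy, and prove the first inequality of Theorem~\ref{thm:main}(i). Unless otherwise stated, $k$ is a complete non-Archimedean field, possibly trivially valued.

\subsection{Entropy on compact spaces}
All measures are Radon probability measures. For a finite partition or cover $\cP$ and a map $\sigma$, we write $\cP^n=\bigvee_{j<n}\sigma^{-j}\cP$. The variational principle holds on all compact Hausdorff spaces, see~\cite[Theorem~1.2]{FTX}. One may restrict it to ergodic measures. Indeed, the topological entropy is the supremum of the entropies of the metrizable factors, and an extreme point of the set of invariant lifts of an ergodic measure is ergodic.

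We shall use two vanishing results of~\cite{FTX}. A surjective morphism with good reduction has zero entropy (Theorem~2 there), and so does an analytic self-map of an affinoid space (Theorem~4 there).

\subsection{The orbit space}
Let $p_0,\dots,p_{n-1}\colon\Gamma_n\to X$ be the projections. Given an ample line bundle $L$ on $X$, put $L_n=\sum_jp_j^*L$. For a reduced closed subscheme $Z\subset\Gamma_n$, let $\deg Z$ be the sum of the $L_n$-degrees of its irreducible components. Changing $L$ multiplies $\deg Z$ by a factor bounded independently of $n$ and $Z$. The Key Lemma of~\cite[\S2.5]{FTX}, which extends a computation of Gromov and Dinh--Sibony, states that
\begin{equation}\label{eq:lov}
\limsup_n\frac1n\log\deg\Gamma_n\le\log\la(f).
\end{equation}

The maps $\Gamma_{n+1}\to\Gamma_n$ forgetting the last point define $\hX$, and those forgetting the first point define $\sigma$. All of them are surjective. The entropy $\htop(f)$ of~\cite{FTX} counts separated finite orbits in $X^{\an}$ that avoid the indeterminacy locus. Such orbits lift to $\hX$, hence $\htop(f)\le\htop(\sigma)$.

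For $x\in\hX$, let $\cH(x)$ be the completion of the union of the completed residue fields of its images in the spaces $\Gamma_n^{\an}$. Then $x$ determines points $x_0,x_1,\ldots\in X(\cH(x))$, and $\cH(\sigma x)$ is the closed subfield generated by the affine coordinates of $x_1,x_2,\dots$

\subsection{Ranks at a given precision}
Fix a closed embedding $X\subset\p^N_k$. A \emph{form} is a multihomogeneous polynomial over $k$ in finitely many of the blocks of variables $z^{(j)}=(z^{(j)}_0,\dots,z^{(j)}_N)$, $j\ge0$. We write $\|P\|$ for the largest absolute value of its coefficients, and $P\circ\sigma$ for the form obtained by shifting the blocks by one.

For $x\in\hX$, let $|P|_x$ be the absolute value of $P$ evaluated at homogeneous coordinates of norm one of $x_0,x_1,\dots$ It is independent of these coordinates, continuous in $x$, multiplicative in $P$, and at most $\|P\|$.

Let $E_n$ be the space of multilinear forms in $z^{(0)},\dots,z^{(n-1)}$. For $0<\rho\le1$, set
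\[
r_n(x,\rho)=\max\left\{\dim_kW,\ W\subset E_n \text{ and } |P|_x\ge\rho\|P\|\text{ for all }P\in W\right\}.
\]
Clearly $1\le r_n(x,\rho)\le\min\{(N+1)^n,[\cH(x):k]\}$.

\begin{lemma}\label{lem:basis}
The number $r_n(x,\rho)$ is the least $r$ for which $E_n$ has an orthonormal basis in which all but $r$ elements satisfy $|P|_x<\rho$. In particular it is upper semicontinuous in $x$.
\end{lemma}

\begin{proof}
Suppose such a basis is given. A subspace of dimension $>r$ contains a non-zero combination $P$ of its small elements, and then $|P|_x<\rho\|P\|$. Hence $r_n(x,\rho)\le r$.

Conversely, the reductions of the forms with $\|P\|\le1$ and $|P|_x<\rho$ make up a $\tilde k$-subspace $S$ of the reduction of $E_n$. Let $r$ be its codimension. Lift a basis of $S$ to forms of this kind, and lift a basis of a complement arbitrarily. This gives an orthonormal basis with $r$ exceptional elements. A form of norm one in their span does not reduce into $S$, so it satisfies $|P|_x\ge\rho$. Hence $r_n(x,\rho)\ge r$.
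\end{proof}

\begin{definition}\label{def:int}
The internal entropy of a $\sigma$-invariant measure $\mu$ is
\[
\hint_\mu=\sup_{X\subset\p^N}\ \sup_{0<\delta<1}\ \limsup_n\frac1n\int\log r_n(x,\delta^n)\,d\mu(x).
\]
\end{definition}

By dominated convergence, $\hint_\mu=0$ if $[\cH(x):k]<\infty$ almost everywhere.

\subsection{Comparison with local degrees}

\begin{proposition}\label{prop:deg}
We have $\hint_\mu\ge\int\log[\cH(x):\cH(\sigma x)]\,d\mu(x)$.
\end{proposition}

\begin{proof}
Fix an embedding and $0<c<1$. Let $(z_i)$ be coordinates of norm one of $x_0$. Call $I\subset\{0,\dots,N\}$ \emph{free at $x$} if
\[
\Big|\sum_{i\in I}a_iz_i\Big|\ge c\max_{i\in I}|a_i|\quad\text{for all }a_i\in\cH(\sigma x).
\]
By density, $I$ fails to be free exactly when $|\sum_I z_i^{(0)}P_i|_x<c\max_I|P_i|_x$ for some forms $P_i$ of a common multidegree in $z^{(1)},z^{(2)},\dots$ This is an open condition on $x$. So the largest cardinality $D_c(x)\ge1$ of a free set is a Borel function.

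Choose $I_j$ free at $\sigma^jx$ for each $j<n$. By induction on $n$, every combination $P$ of the monomials $\prod_jz^{(j)}_{i_j}$ with $i_j\in I_j$ satisfies $|P|_x\ge c^n\|P\|$. Therefore $r_n(x,c^n)\ge\prod_{j<n}D_c(\sigma^jx)$, and $\hint_\mu\ge\int\log D_c\,d\mu$.

All norms on a finite-dimensional space over a complete field are equivalent. So as $c\to0$, $D_c(x)$ increases to the dimension of the $\cH(\sigma x)$-span of the $z_i$. Along the successive Veronese embeddings this dimension increases to $[\cH(x):\cH(\sigma x)]$. Monotone convergence finishes the proof.
\end{proof}

\begin{example}
Theorem~\ref{thm:main}(i) often determines $\hint_\mu$. For $z\mapsto z^q$ and the Dirac mass at the Gauss point, $h_\mu=0$ and $\hint_\mu=\log q$. For multiplication by $m\ge2$ on a Tate curve and the Haar measure of the skeleton, $h_\mu=\hint_\mu=\log m$.

On the other hand, take an automorphism with good reduction and $\la(f)>1$. All its metric entropies vanish and all its local degrees equal $1$. So one cannot replace $\hint_\mu$ by the integral in Theorem~\ref{thm:main}(ii).
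\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The upper bound for rational maps}\label{sec:upper}

We first construct forms that peak along given orbits. We use them to bound $h_\mu(\sigma)+\hint_\mu$ by the degree growth of any subvarieties carrying $\mu$. We fix an embedding $X\subset\p^N$ and take $L=\mathcal{O}(1)$.

\subsection{Peak forms}
Let $\cZ\subset\hX\times\hX$ be a symmetric compact set disjoint from the diagonal. A set $F\subset\hX$ is \emph{$(n,\cZ)$-separated} if for all $x\ne y$ in $F$ there is $j<n$ with $(\sigma^jx,\sigma^jy)\in\cZ$.

A \emph{system} is a finite family of forms $g_a$ of the same multidegree, with no common zero on $\hX$, together with real weights $c_a>0$. It defines continuous functions
\[
\psi_a(x)=\frac{c_a|g_a|_x}{\max_bc_b|g_b|_x}\in[0,1].
\]

\begin{lemma}\label{lem:peak}
There are a system and $0<\theta<1$ such that $\psi_a(x)\psi_a(y)\le\theta$ for all $a$ and all $(x,y)\in\cZ$.
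\end{lemma}

\begin{proof}
Take $(x,y)\in\cZ$. For large $m$ these points have distinct images in $\Gamma_m^{\an}$. The images lie in the analytification of the complement of one hypersurface section, which is affine, so a regular function there takes different absolute values at them. This gives forms $u,v$ of the same multidegree, with $v$ non-zero at both points, and $c>0$ such that $|u|_x<c|v|_x$ and $|u|_y>c|v|_y$, after possibly exchanging $x$ and $y$.

Give $u$ the weight $1$ and $v$ the weight $c$, and add all monomials of this multidegree with a very small weight. In this system $\max_a\psi_a(x)\psi_a(y)<1$. The same inequality holds on a neighborhood of $(x,y)$.

Cover $\cZ$ by finitely many such neighborhoods. Form all products of one member from each of the corresponding systems, multiplying the weights. The functions $\psi$ multiply as well, so the new system satisfies the strict inequality on all of $\cZ$. We conclude by compactness.
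\end{proof}

Let $F$ be $(n,\cZ)$-separated. For $x\in F$ choose indices $a_j$ with $\psi_{a_j}(\sigma^jx)=1$, and put $G_x=\prod_{j<n}g_{a_j}\circ\sigma^j$ and $c_x=\prod_{j<n}c_{a_j}$. Then
\begin{equation}\label{eq:peak}
|G_y|_y>0\quad\text{and}\quad c_x|G_x|_y\le\theta\,c_y|G_y|_y\quad\text{for all }x\ne y\text{ in }F.
\end{equation}

\subsection{Counting separated orbits with their ranks}
Let $Z_n\subset\Gamma_n$ be reduced closed subschemes. Let $\hat Z$ be the set of points of $\hX$ that map into $Z_n^{\an}$ for all $n$.

\begin{proposition}\label{prop:upper}
If $\mu$ is invariant and $\mu(\hat Z)=1$, then
\[
h_\mu(\sigma)+\hint_\mu\le\limsup_n\frac1n\log\deg Z_n.
\]
\end{proposition}

\begin{lemma}\label{lem:count}
Given $\cZ$ and $0<\delta<1$, there are constants $C,m$ such that every finite $(n,\cZ)$-separated set $F\subset\hat Z$ satisfies
\[
\sum_{x\in F}r_n(x,\delta^n)\le Cn^d\deg Z_{n+m}.
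\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Let $\mathcal A=\{A_1,\dots,A_s\}$ be a Borel partition. Choose compact sets $C_i\subset A_i$ so that the complement $C_0$ of their union has small measure $\eta$. Put $\cP=\{C_0,\dots,C_s\}$ and $\cQ=\{C_0,\hX\setminus C_0\}$. Then $h_\mu(\sigma,\mathcal A)\le h_\mu(\sigma,\cP)+\eta\log s$. Let $\cZ$ be the union of the sets $C_i\times C_{i'}$ with $i\ne i'$ and $i,i'\ge1$.

In each atom $A$ of $\cP^n$ of positive measure, pick a point of $A\cap\hat Z$ where $r_n(\cdot,\delta^n)$ takes its maximum $r_A$ on that set. The points picked inside one atom $B$ of $\cQ^n$ are $(n,\cZ)$-separated. Jensen's inequality and Lemma~\ref{lem:count} give
\[
\sum_{A\subset B}\mu(A|B)\log\frac{r_A}{\mu(A|B)}\le\log\sum_{A\subset B}r_A\le\log(Cn^d\deg Z_{n+m}).
\]
Averaging over $B$, we get
\[
H_\mu(\cP^n)+\int\log r_n(x,\delta^n)\,d\mu\le nH_\mu(\cQ)+\log(Cn^d\deg Z_{n+m}).
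\]
Divide by $n$, let $n\to\infty$, and then let $\eta\to0$, so that $H_\mu(\cQ)\to0$. The partition $\mathcal A$, the number $\delta$ and the embedding were arbitrary, so the proposition follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Let $l$ be the least integer with $\theta^l<\delta^n$, so that $l=O(n)$. For $x\in F$, let $W_x\subset E_n$ be a subspace computing $r_n(x,\delta^n)$. The forms in the spaces $G_x^lW_x$ all have the same multidegree. They involve only the first $n+m$ blocks and have degree at most $C'n$ in each, for some integers $m,C'$ independent of $n$ and $F$. Choose a monomial $M_x$ with $|M_x|_x=1$ which raises all these $n+m$ degrees to $C'n$.

We claim that the map
\[
\bigoplus_{x\in F}W_x\longrightarrow H^0(Z_{n+m},C'nL_{n+m}),\qquad(P_x)\mapsto\sum_xM_xG_x^lP_x
\]
is injective. Let $(P_x)$ be non-zero, and choose $y$ maximizing $\|P_y\|c_y^{-l}$. For $x\ne y$, \eqref{eq:peak} gives
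\[
|M_xG_x^lP_x|_y\le\theta^l|G_y|_y^l\,\|P_y\|<|M_yG_y^lP_y|_y.
\]
So the sum does not vanish at $y$, which proves the claim.

It remains to apply to each component of $Z_{n+m}$ the bound $h^0(Z,M)\le(e+1)(M^e)$, valid for $Z$ integral and projective of dimension $e$ and $M$ very ample. To prove it when $e\ge1$, let $H$ be the generic hyperplane section, which is an integral scheme over a purely transcendental extension of $k$. We have $h^0(Z,\mathcal O)\le h^0(H,\mathcal O)$ and $h^0(Z,M)\le h^0(Z,\mathcal O)+h^0(H,M)$. In dimension $0$ both $h^0(\mathcal O)$ and $h^0(M)$ equal the degree, so the bound follows by induction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(i) and of the Corollary}
The first inequality in (i) is Proposition~\ref{prop:deg}. The second one is Proposition~\ref{prop:upper} for $Z_n=\Gamma_n$, combined with~\eqref{eq:lov}.

For the Corollary, recall from~\cite[\S6]{Gig} that $f^*\delta_y=\sum_{f(x)=y}m_f(x)\delta_x$ has integer coefficients and mass $q^d$, and depends continuously on $y$. Where $f$ is \'etale, $m_f(x)=[\cH(x):\cH(f(x))]$. The measure $\mu$ is invariant and $\la(f)=q^d$, so the inequality $\le$ follows from (i).

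The measures $\mu_y=q^{-d}f^*\delta_y$ are the conditional measures of $\mu$ on the fibers of $f$. Hence $h_\mu(f)\ge\int H_{\mu_y}(\cP)\,d\mu(y)$ for every finite Borel partition $\cP$. Put $\eta(y)=-\sum_x\mu_y(x)\log\mu_y(x)$.

Suppose the points of $f^{-1}(y)$ lie in the interiors of distinct atoms of $\cP$. By continuity and integrality, $H_{\mu_{y'}}(\cP)=\eta(y)$ for all $y'$ near $y$. In particular $\eta$ is lower semicontinuous, and it takes finitely many values. Approximate its level sets from inside by compact sets, cover each of these by finitely many such neighborhoods, and join the corresponding partitions. We obtain
\[
h_\mu(f)\ge\int\eta\,d\mu=d\log q-\int\log m_f\,d\mu,
\]
as required.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The lower bound for regular maps}\label{sec:lower}

In this section $f$ is regular, so that $\hX=X^{\an}$. We deduce Theorem~\ref{thm:main}(ii) from the following interpolation statement, which is proved in \S\ref{sec:key}.

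\begin{keylemma}
There are an embedding $X\subset\p^N$, a complete extension $K/k$, a number $0<\delta<1$, and finite sets $S_n\subset X(K)$ for $n\ge2$, such that:
\begin{enumerate}
\item[(a)] $\liminf_n\frac1n\log\#S_n\ge\log\la(f)$;
\item[(b)] for each $a\in S_n$ there is $B_a\in E_n\otimes_kK$ with $\|B_a\|\le1$, $|B_a|_a\ge\delta^n$, and $|B_a|_b=0$ for all $b\in S_n\setminus\{a\}$.
\end{enumerate}
\end{keylemma}

\subsection{Proof of Theorem~\ref{thm:main}(ii)}
We use property (b) in the following form.

\begin{lemma}\label{lem:cell}
Let $T\subset S_n$. Suppose $E_n$ has an orthonormal basis in which all but $r$ elements satisfy $|P|_b<\delta^n$ for every $b\in T$. Then $\#T\le r$.
\end{lemma}

\begin{proof}
Let $B'_a$ be the component of $B_a$ along the $r$ exceptional elements. Fix coordinates of norm one along the orbit of each $b\in T$. The matrix $(B'_a(b))_{a,b\in T}$ is the sum of a diagonal matrix with diagonal entries of absolute value $\ge\delta^n$ and a matrix with entries of absolute value $<\delta^n$. It is therefore invertible, and the $B'_a$ are linearly independent.
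\end{proof}

Let $\nu_n$ be the image in $X^{\an}$ of the uniform probability measure on $S_n$, and let $\mu_n=\frac1n\sum_{j<n}f^j_*\nu_n$. Let $\mu$ be the limit of $\mu_n$ along a non-principal ultrafilter $\omega$. It is invariant. Misiurewicz's argument~\cite{Mis}, \cite[Theorem~8.6]{Wal} gives
\begin{equation}\label{eq:mis}
\lim_\omega\frac1nH_{\nu_n}(\cP^n)\le h_\mu(f)
\end{equation}
for every finite partition $\cP$ whose atoms have $\mu$-null boundaries.

Fix $0<\e<\delta$ and $m\ge1$. Put $\gamma=\log\delta/\log\e$ and $r(y)=r_m(y,\e^m)$. By Lemma~\ref{lem:basis}, each $y\in X^{\an}$ has an open neighborhood $U_y$ and an orthonormal basis of $E_m$ in which all but $r(y)$ elements have absolute value $<\e^m$ on $U_y$. We may assume that $\mu(\partial U_y)=0$.

Approximate the level sets of $r$ from inside by compact sets. Cover each of these by finitely many $U_y$ with $y$ in it, and add finitely many more $U_y$ to cover $X^{\an}$. These open sets generate a partition $\cP$. On an atom of $\cP$, let $R$ be the least value of $r(y)$ among the chosen $U_y$ containing that atom. Then $R\le r$ on our compact sets, so we can arrange that
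\begin{equation}\label{eq:R}
\int\log R\,d\mu\le1+\int\log r_m(x,\e^m)\,d\mu.
\end{equation}
Each atom of $\cP$ thus comes with an orthonormal basis of $E_m$ in which all but $R$ elements are \emph{small}, meaning of absolute value $<\e^m$ on that atom.

Take $0\le s<m$, and let $J_s$ be the set of $j\ge0$ with $j\equiv s\bmod m$ and $j+m\le n$. The intervals $[j,j+m)$ with $j\in J_s$ cover all but at most $2m$ of the indices $0,\dots,n-1$. Let $A$ be an atom of $\cP^n$. On the interval starting at $j$, use the basis attached to the atom of $\cP$ containing $f^j(A)$. On the remaining indices use the coordinates. The tensor product is an orthonormal basis of $E_n$.

An element of this basis with at least $\gamma n/m$ small factors has absolute value $<\e^{\gamma n}=\delta^n$ on $A$. For any $x\in A$, the number of the other elements is at most
\[
2^{n/m}\,(N+1)^{\gamma n+2m}\prod_{j\in J_s}R(f^jx).
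\]
By Lemma~\ref{lem:cell}, this bounds $\nu_n(A)\cdot\#S_n$. Take logarithms, integrate against $\nu_n$, and average over $s$. Since $\log R\ge0$, we obtain
\[
\frac{\log\#S_n}n\le\frac{H_{\nu_n}(\cP^n)}n+\frac1m\int\log R\,d\mu_n+\frac{\log2}m+\Big(\gamma+\frac{2m}n\Big)\log(N+1).
\]
The discontinuities of $R$ form a $\mu$-null set, so we may pass to the limit along $\omega$. By (a), \eqref{eq:mis} and~\eqref{eq:R},
\[
\log\la(f)\le h_\mu(f)+\frac1m\int\log r_m(x,\e^m)\,d\mu+\frac{1+\log2}m+\gamma\log(N+1).
\]
Let $m\to\infty$, and then $\e\to0$, so that $\gamma\to0$. We get $\log\la(f)\le h_\mu(f)+\hint_\mu$. Together with (i), this proves (ii).\qed

\subsection{Proof of the Key Lemma}\label{sec:key}
Start with any embedding $X\subset\p^N$, and put $L=\mathcal O(1)$. We shall replace it by a Veronese embedding at the end.

\subsubsection*{Fixed data}
Choose finitely many tuples $F=(F_0,\dots,F_N)$ of homogeneous polynomials of equal degree over $k^\circ$, such that $f=[F]$ wherever $F\ne0$ on $X$, and such that these open sets cover $X$. By compactness of $X^{\an}$, there is $0<c<1$ such that at each point one of the tuples has norm $\ge c$ in coordinates of norm one.

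Since $X$ is generically smooth, its ideal contains homogeneous polynomials $H_1,\dots,H_{N-d}$ over $k^\circ$ whose Jacobian matrix has rank $N-d$ at the generic point of $X$. In a standard affine chart meeting $X$, let $\Delta(z)$ be the largest absolute value of the maximal minors of this matrix, with $\Delta=1$ if $N=d$. Let $Y$ be the subset of $X$ where $\Delta=0$. Then $\dim Y<d$.

Let $K$ be the completed algebraic closure of $k(u)$ for the Gauss norm, where the $u=(u_{l,i,i'})$ with $1\le l\le d$ and $0\le i,i'\le N$ are indeterminates.

We recall the \L ojasiewicz inequality over an algebraically closed field with an absolute value~\cite{JKS}. If polynomials $P_i$ have a non-empty common zero set $Y$, then on any bounded set $\max_i|P_i(z)|\ge c_1\dist(z,Y)^e$, for some $c_1,e>0$. In our situation it gives
\begin{equation}\label{eq:loj}
\Delta(z)\ge c_1\min\{1,\dist(z,Y)\}^e
\end{equation}
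for all $z\in X(K)$ in the unit polydisc of any of the charts. If $Y$ is empty this follows from the Nullstellensatz, and if $K$ is trivially valued it is obvious.

\subsubsection*{The sets $S_n$}
For $1\le l\le d$, put $U_l=\sum_{i,i'} u_{l,i,i'}z_i^{(0)}z_{i'}^{(n-1)}$. Let $S_n$ be the set of points $a\in X(K)$ such that all $U_l$ vanish at $(a,f^{n-1}a)$. It is a generic linear section of the graph of $f^{n-1}$ in the Segre embedding. By Bertini's theorem,
\[
\#S_n=(L+f^{(n-1)*}L)^d\ge\max_i\,(f^{(n-1)*}L^i\cdot L^{d-i}).
\]
This proves (a).

\subsubsection*{The points of $S_n$ are generic}
Fix $a\in S_n$. For each $j<n$, choose an index $i_j$ at which $f^ja$ has a coordinate of maximal absolute value. From now on we work in the charts $z^{(j)}_{i_j}=1$. The orbit of $a$ becomes a point $\mathbf a$ of the unit polydisc of $K^{Nn}$.

Let $\kappa$ be the residue field of $k(a)\subset K$. Let $\kappa_0\subset\kappa$ be the subfield generated over $\tilde k$ by the reductions of the coordinates of $a$ and $f^{n-1}a$. The transcendence degree of $\kappa/\tilde k$ is at most that of $k(a)/k$, which is at most $d$.

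Split $u$ into the $d$ constant terms $u^0$ of the polynomials $U_l$ and the remaining coefficients $u'$. The equations $U_l(\mathbf a)=0$ show that the reductions $\tilde u^0$ lie in $\kappa_0[\tilde u']$. Since all the $\tilde u$ are algebraically independent over $\tilde k$, we conclude that:
\begin{itemize}
\item $\kappa_0/\tilde k$ has transcendence degree $d$, and in particular $a$ lies over the generic point of $X$;
\item the $\tilde u'$ are algebraically independent over $\kappa$, so the absolute value of $K$ restricts to the Gauss norm on $k(a)[u']$.
\end{itemize}

We claim that $\dist(a,Y)\ge c^n$. Suppose that some $b\in Y(K)$ satisfies $\|a-b\|<c^n$. For each $j<n-1$, choose one of our tuples $F^j$ of norm $\ge c$ at $f^ja$. This norm is attained by the component $F^j_{i_{j+1}}$. Writing $f$ in the charts as $F^j/F^j_{i_{j+1}}$, we find by induction that $\|f^ja-f^jb\|<c^{n-j}$ for all $j<n$. So $\kappa_0$ is contained in the residue field of $k(b)$. This is impossible because $\dim Y<d$, and the claim follows. By~\eqref{eq:loj},
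\begin{equation}\label{eq:minor}
\Delta(a)\ge c_1c^{en}.
\end{equation}

\subsubsection*{A Jacobian estimate}
Let $Q_1,\dots,Q_{Nn}$ be the following polynomials over $K^\circ$ in the $Nn$ affine coordinates:
\begin{itemize}
\item the $N-d$ polynomials $H_i(z^{(0)})$;
\item the $d$ polynomials $U_l$;
\item the polynomials $F^j_{i_{j+1}}(z^{(j)})\,z_i^{(j+1)}-F^j_i(z^{(j)})$, for $j<n-1$ and $i\ne i_{j+1}$.
\end{itemize}
They vanish at $\mathbf a$. Their Jacobian determinant $J$ at $\mathbf a$ is a polynomial in $u'$ over $k(a)$. So $|J|$ is its Gauss norm, which is at least the absolute value of any specialization of $u'$ to zeros and ones.

We can specialize so that the $U_l$ become, up to constants, any $d$ of the affine coordinates in $z^{(0)}$. The Jacobian matrix is then block triangular. Up to sign, its determinant is the complementary maximal minor of $dH$ times $\prod_jF^j_{i_{j+1}}(f^ja)^N$. By~\eqref{eq:minor},
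\[
|J|\ge c_1c^{en}c^{Nn}\ge\delta^n
\]
for some $0<\delta<1$ independent of $n$ and $a$.

\subsubsection*{The interpolating forms}
We use the classical Bezoutian determinant. Taylor expansion at $\mathbf a$ gives
\[
Q_p(z)=\sum_vQ_{pv}(z)\,(z_v-\mathbf a_v),
\]
where $Q_{pv}$ has coefficients in $K^\circ$, involves only variables occurring in $Q_p$, and has degree at most $\deg Q_p$. Set $B_a=\det(Q_{pv})$. Then $\|B_a\|\le1$ and $B_a(\mathbf a)=J$.

Let $b\ne a$ be another point of $S_n$. Since $b$ is generic and $f$ is dominant, the orbit of $b$ lies in the same affine charts. It gives a common zero $\mathbf b\ne\mathbf a$ of the $Q_p$. The matrix $(Q_{pv}(\mathbf b))$ annihilates $\mathbf b-\mathbf a$, hence $B_a(\mathbf b)=0$.

Each block $z^{(j)}$ occurs in at most $2N$ rows of the determinant. So the degree of $B_a$ in $z^{(j)}$ is bounded by an integer $D$ independent of $j$, $n$ and $a$. Homogenized to multidegree $(D,\dots,D)$, $B_a$ is a multilinear form for the $D$-th Veronese embedding of $X$. This proves (b).\qed

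%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A rational map of small entropy on all models}\label{sec:bir}

We prove Theorem~\ref{thm:bir}. The recurrent dynamics of $f$ lies over $x=0$ and $x=\infty$. There the map on the fibers degenerates to a Latt\`es-like map in the sense of~\cite{FR25}. As a result, the corresponding fibers of $\Gamma_n$ are very far from reduced.

Write $w_j=w\circ f^j$. This function has degree $4^j$ in $w$ and $O(4^j)$ in $x$, so $\la_1(f)=\la_2(f)=4$.

\subsection{Reduction to a degree estimate}
Let $Y'\to Y$ be a birational morphism between projective models. It induces a factor map of orbit spaces, so the entropy of the shift can only increase from $Y$ to $Y'$. The same is true of the supremum of $h_\mu(\sigma)+\hint_\mu$. Indeed, invariant measures lift. Moreover the ranks $r_n$ for an embedding of $Y$ are at most those for its Segre product with an embedding of $Y'$, as one sees by multiplying by a monomial of absolute value one. We may thus work on a normal model $Y$ dominating $\p^1\times\p^1$.

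Let $Z_n\subset\Gamma_n\subset Y^n$ be the reduced curve $\{x=0\}\cup\{x=\infty\}$. Since $|x\circ\sigma|=|t||x|$, every invariant measure is carried by $\hat Z$.

\begin{lemma}\label{lem:red}
We have $\deg Z_n=O(n2^n)$.
\end{lemma}

When $k$ is non-Archimedean, Theorem~\ref{thm:bir} follows from this lemma and Proposition~\ref{prop:upper}.

When $k=\C$, we apply Gromov's argument~\cite{Gro} to the curves $Z_n$. By Lelong's inequality, the area of $Z_n$ in a ball of radius $\e/2$ centered on it is bounded below independently of $n$. So an $\e$-separated subset of $Z_n$ has at most $C_\e\deg Z_n$ points. Therefore $\htop(\sigma)=\htop(\sigma|_{\hat Z})\le\log2$.

\subsection{Proof of Lemma~\ref{lem:red}}
We have $\deg Z_n=\sum_{j<n}\sum_C(C\cdot p_j^*L)$, where $C$ runs over the components of $Z_n$. If $p_j$ does not contract $C$, then it maps $C$ onto one of the finitely many components $D$ of $Z_1$, and $(C\cdot p_j^*L)=[k(C):k(D)]\,(D\cdot L)$. It is thus enough to show, for a fixed $D$ and uniformly in $n$, that
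\begin{equation}\label{eq:resdeg}
\sum_{p_j(C)=D}[k(C):k(D)]=O((j+1)2^j).
\end{equation}

Let $v_D$ be the valuation of $D$, normalized by $v_D(x)=\pm1$, and let $\frac1b\Z$ be its value group. Through $p_j^*$, view $v_D$ as a valuation on $k(x,w_j)$. Each $C$ in~\eqref{eq:resdeg} is the center of an extension $v$ of $v_D$ to $k(x,w_0)$. Let $e_v$ and $f_v$ be the ramification index and the residue degree of this extension. Then $[k(C):k(D)]\le f_v$, and the denominator of $v(w_0)$ is at most $be_v$.

The field $k(x,w_0)$ is obtained from $k(x,w_j)$ by successively solving
\begin{equation}\label{eq:chain}
s_iw_{i+1}w_i^4-w_i^2+w_{i+1}=0,\qquad i=j-1,\dots,0,
\end{equation}
where $s_i=s(t^ix)$ has valuation $1$. This system has $4^j$ solutions, counted with multiplicity, in an algebraic closure of the completion of $k(x,w_j)$. Each $v$ is induced by at least $e_vf_v$ of them. Writing $\den$ for the denominator of a rational number, we get
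\[
\sum_vf_v\le b\sum_{\text{solutions}}\frac1{\den v(w_0)}.
\]

Put $\beta=-v(w_{i+1})$ and consider the Newton polygon of~\eqref{eq:chain}. If $\beta<1/2$, then $-v(w_i)$ equals $\beta/2$ for two of the roots and $(1-\beta)/2$ for the other two. If $\beta\ge1/2$, it equals $1/4$ for all four roots. So the last sum is $T_j(-v_D(w))$, where $T_0(\beta)=1/\den\beta$ and
\[
T_j(\beta)=\begin{cases}2T_{j-1}(\beta/2)+2T_{j-1}((1-\beta)/2)&\text{if }\beta<1/2,\\ 4T_{j-1}(1/4)&\text{if }\beta\ge1/2.\end{cases}
\]

Suppose $0<\beta<1/2$ has an even denominator. Then $\beta/2$ and $(1-\beta)/2$ lie in the same interval and have twice that denominator, so $T_j(\beta)=2^j/\den\beta$. It follows that $T_j(\beta)\le2^j$ in this case, and also in the case $\beta\ge1/2$. For any other $\beta$, at least one of $\beta/2$ and $(1-\beta)/2$ falls into one of these two cases. By induction $T_j(\beta)\le(j+1)2^j$ for all $\beta\in\Q$, which proves~\eqref{eq:resdeg}.\qed

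%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Zero entropy without good reduction}\label{sec:zero}

We prove Theorem~\ref{thm:zero}. Base change cannot decrease the entropy, and it preserves good reduction. We may therefore assume that $k$ is algebraically closed.

The terms of top degree of $f$ are $(x^q/t,y^q)$, so $f$ extends to an endomorphism of $\p^2$. On the line at infinity it is conjugate to $z\mapsto z^q$, which has zero entropy. An affine point $P$ with $\|P\|>1$ satisfies $\|f(P)\|\ge\|P\|^q$. It remains to study the compact set $\cK$ of points whose orbit stays in the closed unit bidisc. The orbit $(x_n,y_n)$ of $P\in\cK$ has coordinates in $\cH(P)^\circ$, and satisfies
\begin{equation}\label{eq:orbit}
A(x_n)=y_n+tx_{n+1},\qquad y_{n+1}=y_n^q+x_n+1.
\end{equation}

\subsection{A correspondence over the residue field}
A \emph{path} is a sequence $(u_n)_{n\ge0}$ in an extension of $\tilde k$ such that
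\[
A(u_{n+1})=A(u_n)^q+u_n+1.
\]
By~\eqref{eq:orbit}, each $P\in\cK$ has a path $u_n=\tilde x_n$.

\begin{lemma}\label{lem:paths}
\begin{enumerate}
\item[(i)] Two periodic paths with the same initial term coincide. Along a periodic path we have $A'(u_n)\ne0$.
\item[(ii)] If $u_0$ is transcendental over $\tilde k$, then $\tilde k(u_0,\dots,u_n)$ is separable of degree $q^n$ over $\tilde k(u_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (ii), separability and the upper bound on the degree are clear.

\smallskip
\emph{Residue characteristic $p$.} Here $A'=-1$. Let $\tau$ be the Frobenius map, and consider the coprime elements $\alpha=\tau-1$ and $\beta=\tau\alpha+1$ of the commutative ring $\mathbb F_p[\tau]$. With $w_n=u_n+1$, the relation reads $\alpha w_{n+1}=\beta w_n$. Hence $\alpha^nw_n=\beta^nw_0$.

The difference $(e_n)$ of two paths as in (i) satisfies the same linear relation, with $e_0=0$. So $e_n$ is annihilated by $\alpha^n$. It is also annihilated by $\alpha^m-\beta^m$, where $m$ is a common period. These two elements are coprime, so $e_n=0$.

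For (ii), write $a\alpha^n+b\beta^n=1$. Then $s=aw_0+bw_n$ satisfies $\alpha^ns=w_0$. Thus $w_0$ is a polynomial of degree $p^n$ in $s$, and $[\tilde k(s):\tilde k(w_0)]=p^n$.

\smallskip
\emph{Residue characteristic $0$.} The relation reads $u_{n+1}^2=u_n^4+u_n+1$. Extend the $2$-adic absolute value of $\Q$ to an absolute value $|\cdot|_2$ on a field containing the paths. If $|u_n|_2>1$ then $|u_{n+1}|_2=|u_n|_2^2$, so periodic paths are integral. Their reductions lie in a field of characteristic $2$, where each term determines the next one. The reduced path starting at $0$ is $0,1,1,\dots$, so a periodic path avoids $0$. This gives $A'(u_n)\ne0$.

Two periodic paths $u,u'$ with $u_0=u_0'$ have the same reduction, hence $|u_n\pm u_n'|_2<1$ for all $n$. We have
\[
(u_{n+1}-u'_{n+1})(u_{n+1}+u'_{n+1})=(u_n-u'_n)\big(1+(u_n+u'_n)(u_n^2+u_n'^2)\big).
\]
So $|u_n-u'_n|_2$ increases strictly as soon as it is non-zero. By periodicity it is always zero, which proves (i).

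We prove (ii) by induction on $n$. We must check that $u_n^4+u_n+1$ is not a square in $\tilde k(u_0,\dots,u_n)$. In $\tilde k[[T]]$, solve $v_n^4+v_n+1=T$, and then $v_j^4+v_j+1=v_{j+1}^2$ for $j=n-1,\dots,0$. Hensel's lemma applies at each step, because the constant terms are algebraic integers and so cannot be roots of $4v^3+1$. The series $v_0$ is not constant. By the induction hypothesis, $u_j\mapsto v_j$ embeds $\tilde k(u_0,\dots,u_n)$ in $\tilde k((T))$, where $T$ is not a square.
\end{proof}

\subsection{Lifting paths to orbits}

\begin{lemma}\label{lem:lift}
Let $R$ be either $k^\circ[[s]]$ or the valuation ring of a complete extension of $k$. Let $(u_n)$ be a path in the residue field of $R$ with $A'(u_n)\ne0$ for all $n$, and let $y_0\in R$ be a lift of $A(u_0)$. Then~\eqref{eq:orbit} has a unique solution in $R$ with this $y_0$ such that $x_n$ lifts $u_n$ for all $n$.
\end{lemma}

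\begin{proof}
The local ring $R$ is Henselian and $t$-adically complete. Given any sequence $(x'_n)$ in $R$, define $(x_n)$ and $(y_n)$ recursively as follows. Let $x_n$ be the unique lift of $u_n$ with $A(x_n)=y_n+tx'_{n+1}$, and let $y_{n+1}=y_n^q+x_n+1$. Then $y_{n+1}$ lifts $A(u_{n+1})$, so the recursion continues.

If $a,b$ are two lifts of $u_n$, then $A(a)-A(b)$ is a unit times $a-b$. Hence inputs that are congruent modulo $t^j$ give outputs that are congruent modulo $t^{j+1}$. So the map $(x'_n)\mapsto(x_n)$ has a unique fixed point.
\end{proof}

\begin{lemma}\label{lem:generic}
At most one point $P\in\cK$ has a path with $u_0\notin\tilde k$.
\end{lemma}

\begin{proof}
For such a point, $\tilde y_0=A(u_0)$ is transcendental over $\tilde k$. So $\cH(P)$ contains the completion $M$ of $k(y_0)$ for the Gauss norm. By Lemma~\ref{lem:paths}(ii), the field $\kappa=\tilde k(u_0,u_1,\dots)$ is separable and algebraic over the residue field of $M$. Together with its generators, it is independent of $P$ up to isomorphism.

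Let $M'$ be the completion of the unramified extension of $M$ with residue field $\kappa$. By Hensel's lemma, the inclusion of $\kappa$ in the residue field of $\cH(P)$ lifts to an isometric $M$-embedding $M'\to\cH(P)$. Apply the existence part of Lemma~\ref{lem:lift} in $M'$, and the uniqueness part in $\cH(P)$. We find that $(x_0,y_0)$ is the image of a point of $M'^2$ that does not depend on $P$. This point determines the seminorm $P$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:zero}}
Let $\mu$ be an ergodic measure on $\cK$. We show that $h_\mu(f)=0$. If $\mu$ charges the point of Lemma~\ref{lem:generic}, then $\mu$ is atomic and we are done. Otherwise $\mu$ is carried by the disjoint union of the sets $\{u_0=u\}$ with $u\in\tilde k$, which are open in $\cK$. By inner regularity, one of them has positive measure.

By Poincar\'e recurrence, almost every point of this set has $u_n=u$ for infinitely many $n$. Each of the corresponding initial segments extends to a periodic path. By Lemma~\ref{lem:paths}(i), almost every point of the set therefore follows the unique periodic path starting at $u$. Let $m$ be its minimal period. Then $\mu$ is the average of $m$ ergodic measures for $f^m$, each carried by the points following one of the shifts of this path. It suffices to prove that such a measure $\mu'$ has zero entropy.

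Let $(u_n)$ be the path of $\mu'$, and choose a lift $c\in k^\circ$ of $A(u_0)$. Apply Lemma~\ref{lem:lift} to $R=k^\circ[[s]]$ and $y_0=c+s$. It provides power series $X_n(s)$ and $Y_n(s)$. If $P\in\cK$ follows $(u_n)$, then $s(P)=y_0-c$ has absolute value $<1$. By uniqueness in $\cH(P)^\circ$, we have $x_n=X_n(s(P))$ and $y_n=Y_n(s(P))$.

So $P\mapsto s(P)$ is a homeomorphism from the set of these points onto the open unit disc. It conjugates $f^m$ to $g=Y_m-c$, which lies in $k^\circ[[s]]$ and satisfies $|g(0)|<1$. The map $g$ sends each closed disc $\{|s|\le\rho\}$ with $|g(0)|<\rho<1$ into itself. By ergodicity, one of these affinoid discs carries $\mu'$. By~\cite[Theorem~4]{FTX}, $\mu'$ has zero entropy. The variational principle now gives $\htop(f)=0$.

\smallskip
It remains to rule out good reduction. The affine fixed points of $f$ are given by $y=A(x)-tx$ and $y=y^q+x+1$. Eliminating $y$ gives a monic equation for $x$ over $k^\circ$, so $f$ has a fixed point $a\in(k^\circ)^2$. Its path is constant, hence $|A'(x)|=1$ at $a$ by Lemma~\ref{lem:paths}(i). The trace of $Df(a)$ is $A'(x)/t+qy^{q-1}$, of absolute value $|t|^{-1}$. So $Df(a)$ has an eigenvalue of absolute value $>1$.

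Suppose that some $f^n$ extends to a projective model $\mathfrak X$. Then $a$ extends to a fixed section of $\mathfrak X$. The module $a^*\Omega_{\mathfrak X/k^\circ}$ is finitely generated, and its image in the cotangent space at $a$ is a lattice stable under $f^n$. All eigenvalues of $Df^n(a)$ then lie in $k^\circ$, a contradiction. The same argument applies over any complete extension of $k$.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Entropy and base change}\label{sec:base}

\subsection{Proof of Theorem~\ref{thm:base}(i)}
The projection $\pi\colon\hX_K\to\hX$ is a surjective factor map, so $\htop(\sigma)\le\htop(\sigma_K)$. For the converse, we show that its fibers have polynomial complexity.

\begin{lemma}\label{lem:fiber}
Let $\cZ\subset\hX_K\times\hX_K$ be symmetric, compact and disjoint from the diagonal. There is an integer $b$ such that every $(n,\cZ)$-separated subset $F$ of a fiber $\pi^{-1}(x)$ has at most $(n+1)^b$ elements.
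\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:peak} over $K$, and let $\gamma_1,\dots,\gamma_b\in K$ be all the coefficients of the forms $g_a$. Fix coordinates of norm one for $x$. They also serve as such for every $y\in F$. Evaluating $G_y$ at these coordinates gives an element $G_y(x)\in\cH(x)\otimes_kK$. It lies in the $\cH(x)$-span of the monomials of degree $n$ in the $\gamma_i$, and this span has dimension at most $(n+1)^b$.

The elements $G_y(x)$ are linearly independent over $\cH(x)$. Indeed, consider a non-trivial combination $\sum\alpha_yG_y(x)$, and choose $y$ maximizing $|\alpha_y|/c_y$. By~\eqref{eq:peak}, the image of the combination in $\cH(y)$ has a single dominant term, so it is non-zero.
\end{proof}

We conclude by Bowen's argument~\cite[Theorem~17]{Bow}, which we recall because our spaces need not be metrizable. Let $\fU$ be a finite open cover of $\hX_K$. Choose a symmetric open neighborhood of the diagonal each of whose balls lies in a member of $\fU$, and let $\cZ$ be its complement. Taking a maximal $(n,\cZ)$-separated subset of a fiber, we see that every fiber is covered by $(n+1)^b$ members of $\fU^n$.

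Since $\pi$ is closed, there is a finite open cover $\fV$ of $\hX$ such that the same is true of $\pi^{-1}(V)$ for every $V\in\fV$. Writing $N(\cdot)$ for the least size of a subcover, we obtain
\[
N(\fU^{nl})\le(n+1)^{bl}\,N\Big(\bigvee_{j<l}\sigma^{-nj}\fV\Big)\quad\text{for all }l\ge1.
\]
Hence $h(\sigma_K,\fU)\le\htop(\sigma)+\frac bn\log(n+1)$, and we let $n\to\infty$.\qed

\subsection{Proof of Theorem~\ref{thm:base}(ii)}
Choose a monic separable polynomial $Q\in k^\circ[y]$ of degree $e\ge2$ that is irreducible over $k$. Let $K$ be its splitting field, and set
\[
f(x,y)=\big(x^2,\ Q(y)/x\big).
\]

Let $\zeta_0,\dots,\zeta_n$ be any sequence of roots of $Q$. In an algebraically closed complete extension of $K$, pick $x_0\ne0$ of very small absolute value, independently of $n$. Put $x_j=x_0^{2^j}$ and $y_n=\zeta_n$. By continuity of roots, we can solve $Q(y_j)=x_jy_{j+1}$ for $j=n-1,\dots,0$, with $y_j$ in a fixed small closed disc around $\zeta_j$. These discs are pairwise disjoint over $K$. We obtain $e^{n+1}$ orbits that avoid the indeterminacy locus and are uniformly separated. So $\htop(f_K)\ge\log e$.

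Over $k$, the entropy of $f$ is at most that of the shift on the image of $\hX$ in $(X^{\an})^{\mathbb N}$. An ergodic measure for this shift lies over $|x|=1$, over $x=0$, or over $x=\infty$.

Over $|x|=1$ the map $f$ is regular, and $|y\circ f|=|y|^e$ when $|y|>1$. So the measure is carried by one of the invariant affinoids $\{|x|=1,\,|y|\le1\}$ and $\{|x|=1,\,y=\infty\}$. It has zero entropy by~\cite[Theorem~4]{FTX}.

The fiber $x=0$ contains a single indeterminacy point in $X^{\an}$, because $Q$ is irreducible. All its other points are sent to the fixed point $(0,\infty)$. Likewise, all points of the fiber $x=\infty$ other than $(\infty,\infty)$ are sent to the fixed point $(\infty,0)$. In both cases every sequence is eventually constant, so the measure is a Dirac mass. Thus $\htop(f)=0$.\qed

\end{document}
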